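\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\area}{area}

\title{The critical rate of planar firefighting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fire spreads in the plane, and a player tries to enclose it with barriers built at a constant speed. How fast must the player build?

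We let the velocities of the fire range over any convex body $F$ around the origin, and show that speed $1$, measured in the norm with unit ball $F-F$, never suffices. It follows that the critical speed is $2$ in every normed plane, as conjectured by Bressan for the Euclidean norm and by Deutch, Feldheim and Hod for the $L_p$ norms. We also obtain the exact critical speed for the circular and elliptical models of a fire driven by wind. For the discrete game we determine the critical protection rate of every $\Z^2$-periodic graph within a factor of two, and prove that it equals $2$ for every doubly periodic triangulation.
\end{abstract}

\section{Introduction}

Let $F\subset\R^2$ be a compact convex set with the origin in its interior. The continuous firefighter problem with \emph{velocity set} $F$, due to Bressan~\cite{Br}, is played as follows. A bounded set $B_0$ burns at time $0$. A \emph{strategy} is an increasing family $(\gamma(t))_{t\ge0}$ of $\HH$-measurable, countably rectifiable sets, the barriers built by time $t$. A \emph{trajectory} of the fire is a Lipschitz path $x$ with $x(0)\in B_0$, $\dot x\in F$ almost everywhere, and $x(t)\notin\gamma(t)$ for all $t$ in its domain. The burned set $B(T)$ consists of the points visited by trajectories up to time $T$, and the fire is \emph{contained} if $\bigcup_T B(T)$ is bounded. When barrier length is measured in a norm $w$, a strategy has \emph{speed} $\sigma$ if $\gamma(t)$ has length at most $\sigma t$ for all $t$.

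Write $|\cdot|_F$ for the norm whose unit ball is $F-F$. Our main result bounds the burned area in terms of this norm. It assumes no symmetry of $F$ and nothing about the shape of the barriers.

\begin{thm}\label{thm:main}
Suppose that $B_0\supseteq r_0F$, and let $L(t)$ be the $|\cdot|_F$-length of $\gamma(t)$. If $\inf_{t\le T}\,(r_0+t-L(t))>0$, then
\begin{equation}\label{eq:main}
 \area B(T)\ \ge\ \area(F)\Bigl(r_0^2+2\int_0^T\bigl(r_0+t-L(t)\bigr)\,dt\Bigr).
\end{equation}
In particular, a strategy with $L(t)\le t$ for all $t$ contains no fire with nonempty interior.
\end{thm}

For Euclidean barrier length, this says that the player must build faster than the minimal width of $F$. The bound is sharp in the two best studied settings.

\begin{thm}\label{thm:speed}
Let $B_0$ be bounded, with nonempty interior.
\begin{enumerate}
\item[(i)] Let $w$ be any norm and let $F$ be its unit ball. The fire can be contained at speed $\sigma$ if and only if $\sigma>2$.
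\item[(ii)] Let $w$ be Euclidean. Suppose that $F$ is symmetric about the horizontal axis, that its vertical width $2b$ is its minimal width, and that $F\cap\{x_1\le0\}$ lies in the disc of radius $b$ about the origin. The fire can be contained at speed $\sigma$ if and only if $\sigma>2b$.
\end{enumerate}
\end{thm}

Part (i) proves the conjecture of Deutch, Feldheim and Hod~\cite[Problem~2]{DFH} that the critical speed is $2$ in every $L_p$ plane; its Euclidean case is Bressan's conjecture. Part (ii) covers a unit disc shifted by a constant wind of speed less than $1$, where the critical speed is $2$ whatever the wind. It also covers an ellipse with the origin at a focus, where the critical speed is the length of the minor axis.

Theorem~\ref{thm:main} applies to Hartnell's discrete game~\cite{Ha} as well. There a finite set of vertices of a graph $G$ burns initially. In each turn the player protects some unburned vertices for good, and then the fire spreads to all unprotected neighbors. The \emph{critical protection rate} $C(G)$ is the infimum of those $c$ for which every finite fire can be kept finite with at most $ct$ vertices protected by each time $t$.

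Call $G$ \emph{periodic} if it is connected and locally finite, and $\Z^2$ acts on it freely with finitely many orbits. Such a graph need not be planar. For $\xi\in\Z^2\setminus\{0\}$ put
\[
 \norm{\xi}=\lim_{m\to\infty}\frac{d_G(x,x+m\xi)}{m},
\]
and let $w_G(\xi)$ be the least number of vertices separating the two ends of the cylinder $G/\Z\xi$. Both functions extend to norms on $\R^2$. Let $\rho_-$ and $\rho_+$ be the minimum and maximum of $w_G/\norm{\cdot}$.

\begin{thm}\label{thm:graphs}
Every periodic graph satisfies
\[
 2\rho_-\le C(G)\le\min\{\rho_-+\rho_+,\ 4\rho_-\}.
\]
In particular, $C(G)=2$ for every doubly periodic triangulation $G$ of the plane, and $C(G\,\Box\,[h])=2h$ for its product with a path on $h$ vertices. The $3$-regular honeycomb lattice has critical rate $1$.
\end{thm}

\subsection{Background}

For the Euclidean problem, Bressan~\cite{Br} showed that every speed above $2$ suffices and that speed $1$ does not. Barghi and Winkler~\cite{BaW} later arrived at the same question independently. Containment strategies for non-isotropic fires go back to Bressan, Burago, Friend and Jou~\cite{BBFJ}.

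Sharp thresholds were known for restricted versions. The critical speed in a half-plane is $1$~\cite{BrW}, and for a single spiral barrier it is $2.6144\ldots$~\cite{KLL,BZ}. The general Euclidean lower bound was recently raised to $3/2$ by Schmidt~\cite{Sch}, and to $1.626\ldots$ by Bressan and Talamini~\cite{BT}, who also proved the conjecture for barriers forming a Jordan curve. The main difficulty comes from barriers that only delay the fire and are eventually touched from both sides. Kim, Klein, K\"ubel, Langetepe and Schwarzwald~\cite{Kim} showed that such barriers do help in a related $L_1$ problem.

On graphs, Feldheim and Hod~\cite{FH} found the rates $3/2$ and $3$ for the square lattice with nearest neighbor and strong adjacency, building on an argument of Fogarty~\cite{Fo}. Deutch, Feldheim and Hod~\cite{DFH} extended this to several layers. Their Problem~1 asks for the rate of an arbitrary local connectivity on $\Z^2$, and singles out the $6$-regular and $3$-regular lattices. For these they record the ranges $[1,2]$ and $[\frac12,1]$; see also~\cite{GKP,Dean}. Theorem~\ref{thm:graphs} gives both values.

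\subsection{Outline of the proof for the lower bound}

\textbf{Fronts.} We take two ideas from~\cite{Fo,FH,DFH}. One is to follow fronts that move in fixed directions, counting each obstacle once. The other is to let these fronts lag behind the true fire when convenient. Our fronts form a closed polygon, and there may be arbitrarily many of them. An edge of the polygon is \emph{live} if we rely on it to be burning, and it becomes \emph{idle} when it runs into a barrier. Each front is monotone across its direction of motion. This prevents the polygon from sweeping any region twice, so each piece of barrier is paid for once.

\textbf{Slack and potential.} Delete the idle edges and concatenate the live ones. We keep the resulting path outside a locally convex chain, whose side lengths are recorded by a vector called the \emph{potential}. Without barriers, this chain is the boundary of a polygon close to $(r_0+t)F$. As long as the potential is positive, live edges remain and the burned area grows.

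\textbf{Mirror edges.} When an edge $\xi$ becomes idle, we shrink the chain by the least multiple of $F$ that contains a translate of $\xi$. This multiple is $|\xi|_F$. At the same time the reflected edge $-\xi$ is inserted on the far side of the chain. If the fire later has to run along the back of the barrier, the stored edge pays for that second pass.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} defines the fronts, gives the upper bounds, and reduces Theorems~\ref{thm:main} and~\ref{thm:speed} to the case of finitely many segments (Lemma~\ref{lem:technical}). Section~\ref{sec:growth} introduces the potential and proves two propositions about it. Section~\ref{sec:technical} proves Lemma~\ref{lem:technical}. Section~\ref{sec:graphs} treats periodic graphs.

\subsection{Discussion}

For a Euclidean fire started from the unit disc and a speed $\sigma\le2$, inequality~\eqref{eq:main} reads
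\[
 \area B(t)\ge\pi\bigl((1+t)^2-\sigma t^2/2\bigr).
\]
So the burned area grows quadratically below the critical speed, and at least linearly at it. Quadratic growth for all $\sigma<2$ was obtained in~\cite{BT} in the absence of delaying barriers.

We do not solve Problem~1 of~\cite{DFH} in full. The bounds of Theorem~\ref{thm:graphs} meet exactly when the two norms are proportional. For the two lattices of~\cite{FH} we have $(\rho_-,\rho_+)=(\frac12,1)$ and $(1,2)$, and there it is the upper bound that is attained. Also, the passage from graphs to the plane loses a factor $1+o(1)$, so it says nothing about play at exactly the critical rate.

\subsection{Open problems}

\begin{problem}
Determine $C(G)$ when $\rho_-<\rho_+$. Does it depend only on the norms $\norm{\cdot}$ and $w_G$?
\end{problem}

\begin{problem}
With Euclidean barrier length, for which velocity sets is the critical speed equal to the minimal width?
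\end{problem}

\section{Preliminaries}\label{sec:prelim}

\textbf{Notation and conventions.} Area means outer Lebesgue measure. We use the same letter for an oriented edge and its vector, and subdivide edges freely. Inequalities between vectors are coordinatewise. A strategy is \emph{polygonal} if it consists of finitely many closed segments, each present from some time on.

\textbf{Directions.} Given a polygonal strategy and a small $\eps>0$, put $\theta=1-\eps$ and choose a smooth, strictly convex body $F'$ with
\[
 (1-2\eps)F\subseteq F'\subseteq\theta F.
\]
Choose points $n_1,\dots,n_N$ in counterclockwise order on $\partial F'$, and extend the indices periodically to $\Z$. Let $e_j$ be the linear functional with $e_j(n_j)=1$ and $e_j\le1$ on $F'$. Let $Q=\bigcap_j\{e_j\le1\}$, and let $f_j$ be the side of $Q$ on $\{e_j=1\}$, oriented counterclockwise. By taking the points dense enough and avoiding finitely many directions, we arrange the following.
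\begin{enumerate}
\item[(D1)] The set of directions of the $n_j$ is closed under reversal. No $n_j$ and no $f_j$ is parallel to a segment of the strategy.
\item[(D2)] $Q\subseteq F$, and $e_{j\pm1}\ge\theta$ on the side $f_j$. Also $e_j=a_je_{j-1}+b_je_{j+1}$ with $a_j,b_j>0$.
\item[(D3)] $|\alpha n_j|_{F'}+|\beta n_{j+1}|_{F'}\le(1+\eps)|\alpha n_j+\beta n_{j+1}|_{F'}$ for all $\alpha,\beta\ge0$.
\end{enumerate}
Put $\kappa_j=a_j+b_j-1$. Evaluating at $n_j$ and using strict convexity gives $\kappa_j>0$.

\subsection{The fronts structure}

\begin{defn}
A \emph{fronts structure} is a closed oriented polygonal path, possibly overlapping itself, which is cut into consecutive subpaths $A_1,\dots,A_N$ such that
\begin{equation}\label{eq:monotone}
 \det(n_j,\xi)\ge0\qquad\text{for every edge $\xi$ of $A_j$}.
\end{equation}
We call $A_j$ the $j$-th \emph{front}; it may be a single point. Each edge is marked either \emph{live} or \emph{idle}.
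\end{defn}

For example, $\partial(r_0Q)$ is a fronts structure with its sides as fronts. An \emph{outward move} replaces a subpath by another with the same endpoints, so that the winding number of the path increases by a sum of indicator functions of polygons. We say that these polygons are \emph{swept}.

\begin{lem}\label{lem:once}
If the path of a fronts structure is obtained from $\partial(r_0Q)$ by outward moves, then $r_0Q$ and all the swept polygons have pairwise disjoint interiors.
\end{lem}

\begin{proof}
It suffices to show that a fronts structure has winding number at most $1$ almost everywhere. Translate each $A_j$ by $\Lambda n_j$, and join consecutive fronts by segments. This adds a parallelogram for each edge and a triangle for each junction. They are positively oriented, by~\eqref{eq:monotone} and because $\det(n_j,n_{j+1})>0$, so no winding number decreases. After division by $\Lambda$, the new path converges as $\Lambda\to\infty$ to the convex polygon $n_1\cdots n_N$. Hence its winding number about any fixed point is eventually $1$.
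\end{proof}

\subsection{Proof of the main theorems}

The upper bounds use the logarithmic spirals of~\cite{Br,BBFJ}. Fix a barrier norm $w$. A simple closed Lipschitz curve $J$ surrounding the origin is a \emph{$\sigma$-fence} if $J\cap sF$ has $w$-length at most $\sigma s$ for all $s>0$.

\begin{claim}\label{clm:upper}
If a $\sigma$-fence exists, then every bounded fire can be contained at every speed $\sigma'>\sigma$. A $\sigma$-fence exists in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma>\min_{\partial F}w+\max_{\partial F}w$;
\item[(b)] $F=-F$ and $\sigma>4\min_{\partial F}w$;
\item[(c)] $F$ and $w$ are as in Theorem~\ref{thm:speed}(ii), and $\sigma>2b$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $B_0\subseteq rF$. Dilates of a $\sigma$-fence are $\sigma$-fences, so we may assume that $J$ misses $s_0F$, where $s_0=\sigma'r/(\sigma'-\sigma)$. Then $\gamma(t)=J\cap(r+t)F$ has speed $\sigma'$, and no trajectory reaches $J$.

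Let $p(\varphi)$ be the point of $\partial F$ at polar angle $\varphi$; this is a Lipschitz function of $\varphi$. The spiral $s\mapsto s\,p(\varphi_0+\eta\log s)$, $s\ge1$, lies on $\partial(sF)$ at parameter $s$, and its $w$-speed there is $w(p)+O(\eta)$. We take $\eta$ small.

For (a), let $p(\varphi_0)$ minimize $w$ on $\partial F$. Take one full turn of the spiral and close it with a radial segment.

For (b), take a parallelogram centered at the origin, with long sides parallel to $p(\varphi_0)$. Each long side has $w$-length at most $2s\min_{\partial F}w$ in $sF$. The short sides have fixed length and can be put arbitrarily far away.

For (c), choose $\varphi_0<\pi/2$ with $w(p(\varphi))\le b+\eta$ on $[\varphi_0,\pi]$. Go vertically from the horizontal axis to $p(\varphi_0)$, and follow the spiral to angle $\pi$. Within $sF$ the vertical part has length at most $b\min\{s,1\}$, and the spiral has length at most $(b+O(\eta))\max\{s-1,0\}$. Complete the curve by reflection.
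\end{proof}

The lower bounds rest on the following lemma, proved in Section~\ref{sec:technical}.

\begin{lem}\label{lem:technical}
Theorem~\ref{thm:main} holds for polygonal strategies.
\end{lem}

\begin{proof}[Reduction of Theorem~\ref{thm:main} to Lemma~\ref{lem:technical}]
We replace most of the barrier by polygonal arcs and enclose the rest, as seen by a random fine grid, in small squares.

Fix a small $\eps$ with $T/\eps$ an integer. Fix an integer $K$ such that $F$ contains the $2/K$-neighborhood of $(1-\eps/2)F$, and put $D=2K\operatorname{diam}F+2$. Let $\eta>0$ be small in terms of $\eps$ and $K$.

The set $\gamma(T)$ has finite length and is covered, up to an $\HH$-null set, by countably many $C^1$ curves. Exhaust $\gamma(0)$ and the increments $\gamma(i\eps)\setminus\gamma((i-1)\eps)$ by disjoint compact subsets of these curves, and cover those subsets closely by subarcs. This gives finitely many disjoint compact $C^1$ arcs $\Gamma_m$, times $t_m\in\eps\Z$, and a set $Z$ with $\HH(Z)<\eta$, such that for $0\le i\le T/\eps$
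\[
 \gamma(i\eps)\subseteq Z\cup\bigcup_{t_m\le i\eps}\Gamma_m,
\]
and the arcs in this union have total $|\cdot|_F$-length less than $L(i\eps)+\eta$. We may assume that each $\Gamma_m$ is a graph of slope less than $1$ in suitable orthogonal coordinates, with unit vertical vector $\nu_m$.

Prolong the arcs slightly at both ends, keeping these properties. Choose smooth cutoffs $0\le\chi_m\le1$, equal to $1$ near $\Gamma_m$, with disjoint supports of total area less than $\eps$. We take the support of $\chi_m$ inside the open vertical strip spanned by the prolonged arc. Now let $\lambda>0$ be very small. Let $\Pi_m$ be a polygonal graph inscribed in the prolonged arc, within vertical distance $\lambda$ of it.

Let $X$ be a uniformly random translate of $\lambda\Z^2$. A \emph{step} is a segment between points of $X$ whose vector lies in $K\lambda F$. For any vector $\xi$, the set of $x$ such that $[x,x+\xi]$ meets $Z$ has area $O(|\xi|\eta)$. So the expected number of steps meeting $Z$ is $O_K(\eta/\lambda)$. Around an endpoint of each such step, center a square of side $20D\lambda$. By Markov's inequality and the choice of $\eta$, with probability at least $1-\eps$ these squares have total perimeter at most $\eps$. Assume that this happens.

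Consider the polygonal strategy containing the boundaries of the squares from time $0$, and $\Pi_m$ from time $\max\{0,t_m-2\eps\}$. Apply Lemma~\ref{lem:technical} to it, with velocity set $(1-\eps)F$, initial set $r_0(1-\eps)F$ and final time $T-2\eps$. Discard the burned points that lie in a square, on some $\Pi_m$, or in the support of some $\chi_m$. The remaining set $E$ has area at least $S-O(\eps)$, where $S$ is the right side of~\eqref{eq:main}.

Let $x$ be a trajectory ending in $E$, and let it rest at its endpoint until time $T$. It stays outside the squares at all times. Push it away from the arcs by setting
\[
 \tilde x(t)=x(t)+3D\lambda\sum_m\pm\,\alpha_m(t)\chi_m(x(t))\nu_m .
\]
Here $\alpha_m$ increases linearly from $0$ to $1$ during $[t_m-2\eps,t_m-\eps]$ and is constant otherwise, and the sign records whether $x(t)$ is above or below $\Pi_m$. Each sign is locally constant wherever its term is nonzero. Hence $\tilde x$ is Lipschitz, with velocity in $(1-\eps/2)F$ when $\lambda$ is small. For $t\ge t_m-\eps$, its distance from $\Gamma_m$ is at least $(3D-1)\lambda/\sqrt2>D\lambda$.

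At times that are multiples of $K\lambda$, round $\tilde x$ to the nearest point of $X$, and interpolate linearly. The resulting path starts in $r_0F$, has velocity in $F$, consists of steps, and stays within $D\lambda$ of $\tilde x$. It avoids $\Gamma_m$ from time $t_m-\eps$ on. It also avoids $Z$, since it stays within $4D\lambda$ of $x$. So it is a trajectory for $\gamma$, and it ends at the point of $X$ nearest to the endpoint of $x$.

Thus with probability at least $1-\eps$, the set $B(T)$ contains at least $(S-O(\eps))/\lambda^2$ points of $X$. Averaging over $X$ and letting $\eps\to0$ gives~\eqref{eq:main}.
\end{proof}

\begin{rem}\label{rem:generic}
Suppose that in each rational direction a null set of lines is forbidden. Almost surely no step lies on a forbidden line. So Theorem~\ref{thm:main} remains true if we count only polygonal trajectories whose sides have rational directions and lie on no forbidden line.
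\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Sufficiency follows from parts (a) and (c) of Claim~\ref{clm:upper}. For necessity, translate so that $B_0\supseteq r_0F$ with $r_0>0$. In (i) we have $|\cdot|_F=w/2$. In (ii), $F-F$ contains the disc of radius $2b$, so $|\cdot|_F\le w/(2b)$. In both cases a strategy of the stated critical speed has $L(t)\le t$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Fire growth}\label{sec:growth}

\subsection{Slack and the potential of the fronts structure}

Unroll a fronts structure into a bi-infinite periodic path with fronts $A_j$, $j\in\Z$. For a point $q$ of this path, let $q^+$ be the same point one lap later.

\begin{defn}
A system of \emph{slacks} is a family of continuous functions $s_k$, $k\in\Z$, on the unrolled path, such that $s_k-e_k$ is constant along each live edge, $s_k$ is constant along each idle edge, and $s_{k+N}(q^+)=s_k(q)$. Its \emph{potential} is
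\begin{equation}\label{eq:mu}
 \mu_k=s_k-a_ks_{k-1}-b_ks_{k+1}.
\end{equation}
The \emph{tracked} slacks on $A_j$ are $s_{j-1}$, $s_j$ and $s_{j+1}$.
\end{defn}

By (D2), $\mu_k$ is constant along the path. It is $N$-periodic in $k$, so we regard $\mu$, like $\kappa$, as a vector indexed by $\Z/N\Z$.

For $\xi\ne0$, let $m=m(\xi)$ be the index modulo $N$ for which $\det(\xi,\cdot)=\alpha e_m+\beta e_{m+1}$ with $\alpha>0$ and $\beta\ge0$. Then $e_m(\xi)\ge0>e_{m+1}(\xi)$. Define the \emph{mirror vector} $M(\xi)$ by
\[
 M_m(\xi)=-b_me_{m+1}(\xi),\qquad M_{m+1}(\xi)=a_{m+1}e_m(\xi),
\]
with all other coordinates zero. Thus $M(\xi)\ge0$, and $M(c\xi)=cM(\xi)$ for $c>0$.

The first proposition describes two ways to pay for the loss of a live edge.

\begin{prop}\label{prop:idle}
Let $\zeta$ be a live edge of $A_j$. One can mark $\zeta$ idle and adjust the slacks so that no tracked slack decreases outside the interior of $\zeta$, and the potential becomes
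\begin{equation}\label{eq:pay}
 \mu-|\zeta|_{F'}\,\kappa+M(\zeta).
\end{equation}
If $\zeta$ is parallel to $n_j$, the same can be done with the potential becoming instead
\begin{equation}\label{eq:redeem}
 \mu-M(-\zeta).
\end{equation}
\end{prop}

The second bounds the rate at which the live edges can sweep area.

\begin{prop}\label{prop:flux}
Suppose that $s_j\ge0$ on $A_j$ for all $j$, and that $\mu\ge r\kappa$. Let $\ell_j$ be the sum of the live edges of $A_j$. Then
\[
 \sum_{j=1}^N\det(n_j,\ell_j)\ge2r\area(Q).
\]
\end{prop}

\subsection{Proofs of the potential bounds}

\begin{proof}[Proof of Proposition~\ref{prop:idle}]
Suppose that a sequence $(\eta_k)_{k\in\Z}$ satisfies
\begin{equation}\label{eq:eta}
 \eta_{k+N}=\eta_k+e_k(\zeta)\ \text{ for all }k,\qquad \eta_k\ge0\ \text{ for }j-1\le k\le j+N+1.
\end{equation}
On the part of the path between $\zeta$ and its next copy, replace $s_k$ by $s_k+\eta_k$, and extend periodically. At the start of $\zeta$ we have added $\eta_{k+N}$ to $s_k$, and at its end we have added $\eta_k$. By the first condition the two new values agree, so $\zeta$ can be made idle. This part of the path lies in $A_j,\dots,A_{j+N}$, so by the second condition no tracked slack decreases. The potential changes by
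\[
 (\Delta\eta)_k=\eta_k-a_k\eta_{k-1}-b_k\eta_{k+1}.
\]
It is enough to give $\eta_k$ for $j-1\le k\le j+N+1$, and to check the first condition for $k=j-1,j,j+1$.

Let $\xi\ne0$ satisfy $\det(n_j,\xi)\ge0$. The functional $\det(\xi,\cdot)$ is nonpositive at $n_j$, while $e_{j-1},e_j,e_{j+1}$ are positive there. So $m(\xi)$ has a representative $m$ with $j+1\le m\le j+N-2$. For $j\le k<j+N$ and any $z\in\R^2$, direct substitution gives
\begin{equation}\label{eq:delta}
 \Delta(1)=-\kappa,\qquad \Delta\bigl(e_k(z)\bigr)=0,\qquad \Delta\bigl(\one_{k>m}\,e_k(\xi)\bigr)=M(\xi).
\end{equation}

For~\eqref{eq:pay}, take $\xi=\zeta$ and $c=|\zeta|_{F'}$. Write $\zeta=z-z'$ with $z,z'\in cF'$, and put
\[
 \eta_k=c-e_k(z)+\one_{k>m}\,e_k(\zeta).
\]
Each $\eta_k$ equals $c-e_k(z)$ or $c-e_k(z')$, and so is nonnegative. The range of $m$ gives the first condition in~\eqref{eq:eta}, and~\eqref{eq:delta} gives~\eqref{eq:pay}.

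For~\eqref{eq:redeem}, take $\xi=-\zeta$. If $\zeta$ is a positive multiple of $n_j$, put $\eta_k=\one_{k>m}\,e_k(\zeta)$. Here $m+1$ begins the block of consecutive indices with $e_k(n_j)>0$ that contains $j+N-1,j+N,j+N+1$, so $\eta_k\ge0$. If $\zeta$ is a negative multiple of $n_j$, put
\[
 \eta_k=\one_{k>m}\,e_k(\zeta)-e_k(\zeta)=\one_{k\le m}\,e_k(-\zeta).
\]
Now $m$ ends the block with $e_k(n_j)\ge0$ that contains $j-1,j,j+1$, so again $\eta_k\ge0$. In both cases~\eqref{eq:eta} holds, and $\Delta\eta=-M(-\zeta)$ by~\eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Let $q_j$ be the junction of $A_j$ and $A_{j+1}$. Define $z_j\in\R^2$ by $e_j(z_j)=s_j(q_j)$ and $e_{j+1}(z_j)=s_{j+1}(q_j)$. Both values are nonnegative, and $z_j$ is $N$-periodic. We have $e_{j-1}(z_j)=s_{j-1}(q_j)+\mu_j/a_j$ and $e_{j-1}(f_j)=-\kappa_j/a_j$. Applying $e_{j-1}$ and $e_j$ to both sides now verifies
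\[
 \ell_j=z_j-z_{j-1}+\frac{\mu_j}{\kappa_j}f_j .
\]
Summation by parts gives
\[
 \sum_j\det(n_j,\ell_j)=\sum_j\det(z_j,n_{j+1}-n_j)+\sum_j\frac{\mu_j}{\kappa_j}\det(n_j,f_j).
\]
The vector $n_{j+1}-n_j$ is a positive combination of $f_j$ and $f_{j+1}$, and $\det(\cdot,f_k)$ is a positive multiple of $e_k$. So the first sum on the right is nonnegative. The second is at least $r\sum_j\det(n_j,f_j)=2r\area(Q)$.
\end{proof}

\section{Proof of the main technical statement}\label{sec:technical}

Fix a polygonal strategy with $r_*:=\inf_{t\le T}(r_0+t-L(t))>0$. Choose $\eps$ small, and then the directions of Section~\ref{sec:prelim}. Finally choose a time step $\delta\le\eps$ with
\begin{equation}\label{eq:step}
 (1+\kappa_j)\,\delta<\kappa_jr_*/2\qquad\text{for all }j.
\end{equation}
Constants in $O(\cdot)$ depend only on $F$, $r_0$, $T$ and $L(T)$.

Let $u(q)=\inf\{\tau:q\in\overline{B(\tau)}\}$, a lower semicontinuous function. The barriers are closed and $n_j/\theta\in F$. Therefore
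\begin{equation}\label{eq:spread}
 u(q+dn_j)\le u(q)+\theta d\qquad\text{if $[q,q+dn_j]$ misses $\gamma(\tau)$ for some $\tau>u(q)+\theta d$}.
\end{equation}
Similarly, every point outside $\gamma(T)$ with $u<T$ belongs to $B(T)$.

\subsection{The induction hypothesis}

Put $t_0=\eps r_0$ and
\[
 \psi_j=\min\bigl\{s_j,\ \max\{s_{j-1},s_{j+1}\}\bigr\}.
\]
For $t=t_0,t_0+\delta,\dots$, as long as $t+\delta\le T$, we construct by outward moves a fronts structure with slacks, and a number $r$, such that the following hold.
\begin{enumerate}
\item[(H1)] Each idle edge is parallel to some $n_k$. Each live edge is parallel to some $n_k$ or $f_k$.
\item[(H2)] $s_j\ge0$ on $A_j$, for every $j$.
\item[(H3)] $\mu\ge r\kappa+\sum_{\xi\text{ idle}}M(\xi)$, the sum being over one lap.
\item[(H4)] $u\le t+\min\{0,\psi_j\}$ on the live edges of $A_j$, for every $j$.
\end{enumerate}
The number $r$ equals $r_0+t-t_0$ minus the \emph{payments} made in Step~2 below. We show there that the payments total at most $\frac{1+\eps}{1-2\eps}L(t+\delta)$. Hence, for small $\eps$,
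\begin{equation}\label{eq:r}
 r\ge r_0+(t+\delta)-L(t+\delta)-O(\eps)\ge r_*/2.
\end{equation}
By~\eqref{eq:mu}, (H3),~\eqref{eq:step} and~\eqref{eq:r}, at any point of the path
\begin{equation}\label{eq:convex}
 s_{j-1}\ge-\delta\ \text{ and }\ s_{j+1}\ge-\delta\quad\Longrightarrow\quad s_j\ge r\kappa_j-(1+\kappa_j)\delta>0.
\end{equation}

At time $t_0$ take $\partial(r_0Q)$, with all edges live and $s_k=e_k-r_0$. Then $\mu=r_0\kappa$ and $u=0$ on the path. By (D2), $\psi_j\ge-\eps r_0$ on $A_j$. So (H1)--(H4) hold.

\subsection{Precise evolution of the fronts structure}

A round begins by adding $\delta$ to $t$ and $r$, and subtracting $\delta$ from every slack. This adds $\delta\kappa$ to $\mu$, so (H1), (H3) and (H4) persist. In place of (H2) we have $s_j\ge-\delta$ on $A_j$. Every point that is live at this moment has $u\le t-\delta$. Put $W=\gamma(t+\delta)$.

We now treat $A_1,\dots,A_N$ in turn. The treatment of $A_j$ restores $s_j\ge0$ on $A_j$. It preserves (H1), (H3) and (H4), and does not lower the minimum of $s_k$ on $A_k$ for any other $k$. So the induction hypothesis holds at the end of the round. While treating $A_j$, we call the direction $n_j$ \emph{up}, and edges parallel to it \emph{vertical}.

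\medskip\noindent\textbf{Step 1: advancing.}
Let $q$ lie on a live non-vertical edge of $A_j$. If this edge belonged to $A_j$ when the round began, put $d(q)=\delta$. Otherwise put $d(q)=\max\{0,-s_j(q)\}$. Move $q$ up to $q+d(q)n_j$, stopping early if it meets $W$.

By (H1) and (D1), only finitely many points of the edge lie in $W$. After removing these and finitely many others, we are left with open intervals on which the displacement is affine, and on which either all points or none are stopped. Replace each interval by the other three sides of the trapezoid it sweeps. Mark the new edges live and extend the slacks along them. These are outward moves, and they preserve~\eqref{eq:monotone}.

In both cases $u(q)+\theta d(q)\le t$: in the first because $u(q)\le t-\delta$, and in the second because (H4) gives $u(q)\le t-d(q)$. Moving up by $d\,n_j$ increases $u$ by at most $\theta d$, by~\eqref{eq:spread}. It increases $\psi_j$ by at least $\theta d$, by (D2). With lower semicontinuity, this gives (H4) on the new edges, and $u\le t$ on the trapezoids.

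The top of an unstopped trapezoid has $s_j\ge0$. It is parallel to its base or to $f_j$, as (H1) requires.

\medskip\noindent\textbf{Step 2: paying for barriers.}
Let $\xi\subseteq W$ be the top of a stopped trapezoid. By (D1), $\xi=\alpha n_k+\beta n_{k+1}$ for some $k$, with $\alpha,\beta>0$. Replace $\xi$ by the edge $\alpha n_k$ followed by $\beta n_{k+1}$. This outward move sweeps a triangle on the far side of $\xi$. It preserves~\eqref{eq:monotone}, because $\det(n_j,\xi)>0$ and both $n_j$ and $-n_j$ are among our directions.

Make the two new edges idle using~\eqref{eq:pay}, and subtract their $|\cdot|_{F'}$-lengths from $r$. This is the payment for $\xi$. By (D3) it is at most $\frac{1+\eps}{1-2\eps}|\xi|_F$. Hypothesis (H3) is preserved. The slacks on the two idle edges equal those at the endpoints of $\xi$, and elsewhere no tracked slack decreases. So (H4) and the lower bounds on the slacks persist too.

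No part of a barrier is paid for twice. Indeed, the trapezoid below $\xi$ and the triangle above it are nondegenerate, by (D1) and (H1). Together they cover a neighborhood of each interior point of $\xi$. By Lemma~\ref{lem:once}, two stopped tops, from this or any earlier treatment, cannot share a segment. All of them lie in $W$, so their total $|\cdot|_F$-length is at most $L(t+\delta)$. This proves~\eqref{eq:r}, and we may use~\eqref{eq:convex}.

\medskip\noindent\textbf{Step 3: lifting.}
At this stage $s_j\ge0$ on every live non-vertical edge of $A_j$. We claim that $s_j\ge0$ somewhere on $A_j$. If not, all live edges of $A_j$ are vertical. Since $e_{j\pm1}(n_j)>0$, the three tracked slacks then attain their maxima on $A_j$ at the same point. But $s_{j-1}\ge-\delta$ at the first point of $A_j$, and $s_{j+1}\ge-\delta$ at its last point. This contradicts~\eqref{eq:convex}.

Call a subpath of $A_j$ a \emph{dip} if its live edges are vertical, and $s_j$ takes the same value at both ends and does not exceed that value in between. The live edges of a dip sum to zero. To \emph{lift} the dip, delete its live edges and concatenate its idle ones. Each idle edge is translated up by a nonnegative amount, so by~\eqref{eq:monotone} this is an outward move. It changes neither the potential nor any slack outside the dip.

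Lift each excursion of $s_j$ below $0$ that begins and ends at value $0$. Then $s_j$ is negative only on an initial and a final part of $A_j$, either of which may be empty.

Let $P$ be the subpath from the first point of $A_j$ to the first point at which $s_j\ge0$. If $P$ is a single point, Steps 4 and 5 do nothing to it. Otherwise, lift the excursions of $s_j$ below its running maximum along $P$. Now all live edges of $P$ point up, and the last edge of $P$ is live.

\medskip\noindent\textbf{Step 4: cancelling.}
Suppose that $P$ has an idle edge pointing down. Let $\xi$ be the last such edge, and let $\zeta$ be the first live edge after it. Shorten the longer of the two, keeping the part nearer to the other, so that $\zeta=-\xi$. Make $\zeta$ idle using~\eqref{eq:redeem}. Then delete $\xi$ and $\zeta$, and translate the idle edges between them by $\zeta$.

This is an outward move. Both sides of (H3) decrease by $M(\xi)$, and no tracked slack decreases. Redefine $P$ using the new slacks, which can only shorten it, and repeat. Each repetition reduces the number of edges of $P$, so eventually no edge of $P$ points down.

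\medskip\noindent\textbf{Step 5: handing over.}
Transfer $P$ from $A_j$ to $A_{j-1}$. Each edge of $P$ has the direction of some $n_k$, satisfies~\eqref{eq:monotone} for $j$, and does not point down. By (D1) it satisfies~\eqref{eq:monotone} for $j-1$. The slack $s_{j-1}$ is nondecreasing along $P$, so its minimum on $A_{j-1}$ is unchanged.

On $P$ we have $s_j\le0$ and $s_{j-1}\ge-\delta$. By~\eqref{eq:convex}, $s_{j+1}<-\delta\le s_{j-1}$ there, and hence
\[
 \psi_j=\min\{s_j,s_{j-1}\}\le\psi_{j-1}\qquad\text{on }P.
\]
So (H4) survives the transfer.

The final part of $A_j$, starting at the last point with $s_j\ge0$, is treated in mirror image. After lifting, its live edges point down. Its upward idle edges are cancelled against preceding live edges, using the case of~\eqref{eq:redeem} in which $\zeta$ points down. The part is then transferred to $A_{j+1}$. What remains of $A_j$ has $s_j\ge0$, which completes its treatment.

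\subsection{The burned area}

\begin{proof}[Proof of Lemma~\ref{lem:technical}]
By Lemma~\ref{lem:once}, the polygon $r_0Q$ and all trapezoids of Step~1 have disjoint interiors. They satisfy $u<T$, so they lie in $B(T)$ up to a null set.

A live edge $\xi$ that belongs to $A_j$ at the start of a round sweeps area $\delta\det(n_j,\xi)$ unless it is stopped. The top and base of a trapezoid have the same value of $\det(n_j,\cdot)$, and all stopped tops together have length at most $L(T)$. So stopping loses area $O(\delta)$ over all rounds. Proposition~\ref{prop:flux} and~\eqref{eq:r} give
\[
 \area B(T)\ge\area(Q)\Bigl(r_0^2+2\delta\sum_t\bigl(r_0+t-L(t+\delta)-O(\eps)\bigr)\Bigr)-O(\delta),
\]
where $t$ runs over the starting times of the rounds. Since $L$ is monotone and $Q\supseteq(1-2\eps)F$, letting $\delta\to0$ and then $\eps\to0$ yields~\eqref{eq:main}.
\end{proof}

\section{Periodic graphs}\label{sec:graphs}

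Identify the vertex set of $G$ with $\Z^2\times I$ for a finite set $I$, and let $\pi$ be the projection to $\Z^2$. We say that a vertex lies in a planar set if its projection does. Subadditivity shows that $\norm{\cdot}$ extends to a norm, with $\norm{\xi}\le d_G(x,x+\xi)$. Hence
\begin{equation}\label{eq:stable}
 d_G(x,y)\ge\norm{\pi x-\pi y}-O(1).
\end{equation}
In this section $F$ is the unit ball of $\norm{\cdot}$, and $w=w_G$.

\subsection{The cost of a cut}

A \emph{periodic flow} is a $\Z^2$-invariant function $\varphi\ge0$ on oriented edges such that, at each vertex, inflow and outflow are equal and at most $1$. Its \emph{drift} is $p=\sum\varphi(x,y)(\pi y-\pi x)$, summed over orbits of oriented edges. The drifts form a compact, convex, symmetric set $\mathcal P$. It has nonempty interior, since the translates of a path from $x$ to $x+\xi$ carry a flow with drift in direction $\xi$.

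\begin{prop}\label{prop:cut}
We have $w(\xi)=\max_{p\in\mathcal P}\det(p,\xi)$, so $w$ extends to a norm. For a doubly periodic triangulation $w=\norm{\cdot}$, and for the honeycomb lattice $w=\frac12\norm{\cdot}$. Replacing $G$ by $G\,\Box\,[h]$ preserves $\norm{\cdot}$ and multiplies $w$ by $h$.
\end{prop}

\begin{proof}
A periodic flow carries a net amount $|\det(p,\xi)|$ from one end of $G/\Z\xi$ to the other, and at most $1$ through each vertex. So $|\det(p,\xi)|\le w(\xi)$. Conversely, Menger's theorem and compactness give $w(\xi)$ disjoint double rays joining the ends. Send a unit flow along each, and average the lifted flow over translations in a large square. Any limit point is a periodic flow carrying the same net amount.

In a planar graph, a path from $x$ to $x+\xi$ projects to a closed walk that separates the ends of the cylinder. So $w(\xi)\le d_G(x,x+\xi)$, and $w\le\norm{\cdot}$ by homogeneity. In a triangulation, every separating set contains a cycle around the cylinder, as in the game of Hex. Such a cycle has at least $\norm{\xi}$ vertices, so $w=\norm{\cdot}$.

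In the honeycomb lattice, minimal separating sets correspond to closed curves around the cylinder that pass from face to face through vertices. Faces sharing a vertex are adjacent, so $w$ is the norm $\norm{\cdot}$ of the dual $6$-regular lattice. Two steps in the honeycomb make one step of that lattice, which gives the factor $\frac12$.

Finally, in $G\,\Box\,[h]$ both a separating set and a family of disjoint double rays can be repeated in every layer. Distances change by a bounded amount.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:graphs}}

By Proposition~\ref{prop:cut}, it suffices to prove the two inequalities.

\begin{proof}[Proof of the upper bound]
Let $\min\{\rho_-+\rho_+,4\rho_-\}<\sigma<c$. Approximating a fence from Claim~\ref{clm:upper}, we obtain a $\sigma$-fence that is a simple polygon with rational vertices. We may scale it to have integer vertices. Now dilate it by a large integer $m$.

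Along a side $m\xi$, take the corresponding part of the lift of a minimum separating set of $G/\Z\xi$, translated to lie within bounded distance of that side. Add all vertices within a large constant distance of the corners. The resulting set separates any given finite fire from infinity when $m$ is large. It has at most $\sigma s+O(1)$ vertices in $sF$, uniformly in $m$, and its distance from the origin tends to infinity with $m$.

Protect its vertices at rate $c$, in order of increasing norm. By~\eqref{eq:stable} the fire needs time $s-O(1)$ to reach norm $s$. So for large $m$ each vertex is protected in time.
\end{proof}

For the lower bound we turn a containing play on $G$ into a continuous strategy. Given a play, let $P(t)$ be the set protected by time $t$. Let $u(x)$ now denote the time at which the vertex $x$ burns, or $\infty$ if it never does. For adjacent $x,y$ with $u(x)<\infty$,
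\begin{equation}\label{eq:discrete}
 u(y)\le u(x)+1\qquad\text{or}\qquad y\in P(u(x)+1).
\end{equation}
We also view $u$ as a function on the plane, by rounding to $\Z^2$ and fixing an element of $I$.

We use special functions of bounded variation~\cite{AFP}, which De Lellis and Robyr~\cite{DLR} applied to the continuous problem. For $v\in SBV$, write $\nabla v$ for its approximate gradient, $J_v$ for its jump set, and $v^-<v^+$ for its traces on $J_v$. The next lemma approximates a play at a single scale. Its proof is postponed to Section~\ref{sec:aux}.

\begin{lem}\label{lem:scale}
Fix $c>0$, $K\ge2$, $0<\eta<1$, and an open $\norm{\cdot}$-ball or annulus $\Omega$ centered at the origin. If $R$ is large enough, then for every play with $|P(t)|\le ct$ there is $v\in SBV(R\Omega)$, with $0\le v\le KR$ and $\HH(J_v)<\infty$, such that:
\begin{enumerate}
\item[(a)] $\int_{R\Omega}|v-\min\{u,KR\}|\le\eta R^3$, and $v=0$ on $RF\cap R\Omega$ if all vertices in $RF$ burn initially;
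\item[(b)] $\nabla v\cdot\xi\le\norm{\xi}$ for all $\xi$, almost everywhere;
\item[(c)] for $0\le t\le KR/2$, the $w$-length of $J_v\cap\{v^-\le t\}$ is at most $|P(t+\eta R)\cap R\Omega|+\eta R$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of the lower bound]
Let $c<2\rho_-$. Choose a large integer $K$, put $\eta=K^{-6}$, and then choose $n$ large. Suppose that a play with $|P(t)|\le ct$ contains the fire started from all vertices in $nF$. Constants in $O(\cdot)$ depend only on $G$ and $c$.

\medskip\noindent\textbf{Overlapping annuli.}
Put $R_k=2^kn$ for $k\ge0$. Divide $\{R_k<\norm{x}<2R_k\}$ into $K^2$ open annuli of equal width. One of them, the \emph{collar} $U_k$, contains at most $cR_k/K$ vertices of $P(KR_k)$. Let $\Omega_k$ be the open annulus extending from the inner boundary of $U_{k-1}$ to the outer boundary of $U_k$; for $k=0$ take a ball instead.

There are finitely many possible shapes $\Omega_k/R_k$. So for large $n$, Lemma~\ref{lem:scale} with $R=R_k$ gives a function $v_k$ on $\Omega_k$ for every $k$. Since the fire is contained, there is $k_*\ge1$ for which we may take $v_{k_*}\equiv KR_{k_*}$. We use only $k\le k_*$, and represent each $v_k$ by its approximate limits.

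For $k<k_*$, call a point of $U_k$ \emph{bad} if $v_k$ or $v_{k+1}$ has no approximate limit there, or if
\[
 \bigl|v_k-\min\{v_{k+1},KR_k\}\bigr|>R_k/(3K^3).
\]
By (a), the bad points have area $O(\eta K^3R_k^2)$. So there are $\norm{\cdot}$-circles $S_k^-$ and $S_k^+$, in the inner and outer thirds of $U_k$ respectively, on which the bad points have length $O(R_k/K)$.

\medskip\noindent\textbf{A continuous strategy.}
Let $\gamma(t)$ be the union, over all $k<k_*$ with $R_k\le2(n+t)$, of the following sets:
\begin{itemize}
\item the points of $J_{v_k}$ with $v_k^-\le\min\{(1+1/K)t,\ KR_k/2\}$;
\item the bad points of $S_k^-$ and $S_k^+$;
\item the whole of $S_k^+$, if $t\ge KR_k/4$.
\end{itemize}
Apply (c) to the sets of the first kind. Every vertex counted belongs to $P(t+O((n+t)/K))$, and a vertex is counted twice only if it lies in $U_k\cap P(KR_k)$ for some $k$. The radii $R_k$ involved sum to $O(n+t)$, and those of the complete circles sum to $O(t/K)$. So $\gamma(t)$ has $w$-length at most $ct+O((n+t)/K)$.

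Since $|\cdot|_F=\frac12\norm{\cdot}\le w/(2\rho_-)$, we have $L(t)\le t+n/2$ for large $K$. By Theorem~\ref{thm:main}, the continuous fire started from $\frac34nF$ is unbounded.

We use the slicing theorem~\cite[Theorem~3.108]{AFP}. In each direction, almost every line meets the approximate discontinuity set of $v_k$ in finitely many points, all in $J_{v_k}$. Between these points $v_k$ is absolutely continuous, with derivative given by $\nabla v_k$, and its one-sided limits at them are $v_k^\pm$. Forbid the lines on which this fails, or on which (b) fails on a set of positive length. By Remark~\ref{rem:generic}, some polygonal trajectory $x$ using no forbidden line reaches $S^+_{k_*-1}$. Stop it when it first does so.

\medskip\noindent\textbf{Following the trajectory.}
Give $x$ an index, initially $0$. The index changes from $k$ to $k+1$ when $x$ meets $S_k^+$, and from $k+1$ to $k$ when it meets $S_k^-$. While the index is $k<k_*$, we have $x(t)\in\Omega_k$ and hence $R_k\le2(n+t)$. We also have $t<KR_k/4$, because $x$ has yet to reach $S_k^+$.

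We claim that, with $k$ the current index,
\begin{equation}\label{eq:follow}
 v_k(x(t))\le(1+1/K)\,t .
\end{equation}
Initially $v_0=0$. Between index changes, $v_k(x(t))$ grows at rate at most $1$ until $x$ meets $J_{v_k}$, by (b). At a first such meeting we would have $v_k^-\le(1+1/K)t<KR_k/2$, so that $x(t)\in\gamma(t)$. Thus no meeting occurs.

A change of index in $U_k$ occurs at a point that is not bad, so it increases the left side of~\eqref{eq:follow} by at most $R_k/(3K^3)$. For a change from $k$ to $k+1$ this uses $v_k<KR_k/2$, which makes the truncation irrelevant. Since the previous change, or since the start, $x$ has crossed the middle third of $U_k$. That takes time at least $R_k/(3K^2)$. So these increases total at most $t/K$, and~\eqref{eq:follow} follows by induction over the changes.

At the last change,~\eqref{eq:follow} gives $KR_{k_*}\le(1+1/K)t<KR_{k_*-1}/2$, a contradiction.
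\end{proof}

\subsection{Proof of the auxiliary lemma}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Suppose that the lemma fails along a sequence of plays with $R\to\infty$. We find a subsequence with a limit $v$ on $\Omega$, such that $R\,v(\cdot/R)$ has all the required properties for large $R$.

\medskip\noindent\textbf{Compactness.}
Interpolate $\min\{u,KR\}$ linearly on a periodic triangulation of $\Z^2$. Set the result to zero on the triangles within a large constant distance of $P(2KR)$; there are $O(R)$ of these. Divide both the argument and the value by $R$, obtaining $v_R$ on $\Omega$.

By~\eqref{eq:discrete} and connectivity, $|v_R|$, $|\nabla v_R|$ and $\HH(J_{v_R})$ are uniformly bounded. By Ambrosio's closure and compactness theorems~\cite[Theorems~4.7 and~4.8]{AFP}, a subsequence converges in $L^1$ to some $v\in SBV(\Omega)$, with $\HH(J_v)<\infty$ and $\nabla v_R\rightharpoonup\nabla v$ weakly in $L^1$. By~\eqref{eq:discrete} again, the limit does not depend on the chosen element of $I$. This gives (a), after passing to a subsequence along which its last hypothesis always holds or always fails.

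\medskip\noindent\textbf{The gradient.}
Fix $\xi\in\Z^2$, and let $d=\max_xd_G(x,x+\xi)$. For $y$ outside a set of area $O_\xi(1/R)$, condition~\eqref{eq:discrete} gives
\[
 \int_0^1\nabla v_R(y+s\xi/R)\cdot\xi\,ds=R\bigl(v_R(y+\xi/R)-v_R(y)\bigr)\le d .
\]
In the weak limit, $\nabla v\cdot\xi\le d$ almost everywhere. Applying this to the multiples of $\xi$ gives (b).

\medskip\noindent\textbf{The jumps.}
Let $b<K$ be a positive multiple of $\eta/2$. Put mass $1/R$ at $\pi y/R$ for each $y\in P(bR+1)$. Along a further subsequence these measures converge vaguely on $\Omega$ to a measure $\nu_b$, for each such $b$.

Let $\varphi$ be a periodic flow with drift $p$. Let $g\colon\R\to[0,1]$ be smooth and nonincreasing, with $g=0$ on $[b,\infty)$ and bounded derivative. Let $\zeta\ge0$ be smooth with compact support in $\Omega$. Write $g_x=g(u(x)/R)$ and $\zeta_x=\zeta(\pi x/R)$, with $g(\infty)=0$. Conservation of the flow, followed by~\eqref{eq:discrete}, gives
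\begin{align*}
 \sum_{(x,y)}\varphi(x,y)\,g_x(\zeta_y-\zeta_x)
 &=\sum_{(x,y)}\varphi(x,y)\,\zeta_y(g_x-g_y)\\
 &\le\sum_y\zeta_y\Bigl(\one_{y\in P(bR+1)}+\frac{\sup|g'|}{R}\Bigr).
\end{align*}
Divide by $R$ and pass to the limit:
\[
 \int g(v)\,p\cdot\nabla\zeta\ \le\ \int\zeta\,d\nu_b+|I|\sup|g'|\int\zeta .
\]
So the measure $-p\cdot D(g\circ v)$ is at most $\nu_b$ plus a multiple of Lebesgue measure. Restrict this inequality to $J_v$, which has zero area. With $\mathbf n$ the unit normal pointing to the side of $v^+$, we get
\[
 \bigl(g(v^-)-g(v^+)\bigr)(p\cdot\mathbf n)\,\HH|_{J_v}\le\nu_b .
\]

Take the supremum over a countable dense set of drifts, and over countably many $g$, one dropping from $1$ to $0$ within each rational interval below $b$. Wherever $v^-<b$, the first factor attains the value $1$. By Proposition~\ref{prop:cut}, the supremum of $p\cdot\mathbf n$ is the $w$-norm of the unit tangent. Hence the $w$-length of $J_v\cap\{v^-<b\}$ is at most
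\[
 \nu_b(\Omega)\le\liminf_{R\to\infty}\frac{|P(bR+1)\cap R\Omega|}{R}.
\]
Given $t\le KR/2$, apply this with the value of $b$ in $(t/R,\ t/R+\eta/2]$. There are finitely many values of $b$, so (c) holds for all large $R$. This contradicts the choice of the sequence.
\end{proof}

\end{document}
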